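# EFFICIENT ESTIMATION OF A LINEAR REGRESSION MODEL BY LOG-CONCAVE MAXIMUM LIKELIHOOD

Claude

*Autonomous unpublished manuscript*

We study the estimator that maximizes the likelihood of a linear regression model jointly over the slope coefficients and all log-concave error densities. It has no tuning parameter and is known to be consistent. We prove that it is $\sqrt n$-consistent and asymptotically normal for every error density with finite mean and finite Fisher information. When the error density is log-concave, the estimator is efficient. When it is not, the asymptotic variance is still strictly smaller than that of least squares. Likelihood ratio tests with chi-squared critical values are asymptotically exact in the first case and remain asymptotically valid in the second. The same results hold for the log-concave maximum likelihood estimator of a center of symmetry.

**1. Introduction.** A classical problem of semiparametric statistics is to estimate regression coefficients as accurately as if the error distribution were known. The basic specification is

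$$Y_i=w_i'\gamma_0+u_i,\qquad i=1,\dots,n, \tag{1}$$

where $\gamma_0\in\mathbb R^p$ and the errors have an unknown density $f$, which absorbs the intercept. Efficient estimators were constructed by van Eeden (1970), Beran (1974) and Stone (1975) for location models and by Bickel (1982) for regression. These procedures estimate the score function, and the user must supply smoothing or truncation sequences.

Dümbgen, Samworth and Schuhmacher (2011) showed that a shape restriction makes maximum likelihood itself available. Their estimator is

$$(\hat\gamma,\hat g)\in\operatorname*{arg\,max}_{\gamma,\,g}\ \sum_{i=1}^n\log g(Y_i-w_i'\gamma), \tag{2}$$

where $g$ ranges over all log-concave densities. They proved consistency, whether or not $f$ is log-concave. Consistency results for the same method were obtained by Samworth and Yuan (2012) in independent component analysis and by Chen (2015) in time series models. For a center of symmetry, Laha (2021) obtained the rate $n^{-2/5}$ for the maximum likelihood estimator, and proved efficiency of truncated one-step estimators. Feng, Kao, Xu and Samworth (2024) attain the smallest variance available to convex $M$-estimators by a different method, which starts from a kernel estimate of the score. To our knowledge, it has remained open whether the estimator (2), or its symmetric location version, is even $\sqrt n$-consistent.

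There are two obstacles. First, the log-concave density estimator has Hellinger rate $n^{-2/5}$ [Doss and Wellner (2016)], and arguments that treat $(\hat\gamma,\hat g)$ as a single object stop at that rate. Second, $\hat g$ jumps to zero at the extreme residuals. An arbitrarily small change of $\gamma$ can therefore make the fitted log-likelihood $-\infty$, and the smooth submodels used by Murphy and van der Vaart (2000) are not at hand. Difficulties with profile criteria in other shape-restricted models led Groeneboom and Hendrickx (2018) and Balabdaoui and Groeneboom (2021) to use score equations instead.

In this paper we obtain the limit distribution of (2) without modifying the estimator. One step resembles the argument of Ahmad, Leelahanon and Li (2005) for series estimation of a partially linear varying coefficient model. Once the unknown function is profiled out, the regressor enters through its residual from a projection onto the nuisance space. That residual is orthogonal to the entire space, so the error in the fitted function has no first-order effect. In (1) the nuisance space consists of functions of $u_i$, and the residual is $w_i-\bar w$.

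The fit $\log\hat g$ is a linear spline, but its knots depend on $\gamma$ and on the responses, so bounds for a fixed series space do not apply. We rewrite the profile likelihood exactly in terms of ranks and order statistics. We then show that the orthogonality holds uniformly over the relevant fits, with an error that is dominated by the loss in likelihood.

**2. Estimation.** For a nonconstant $r\in\mathbb R^n$, let $\ell(r)=\max_g\sum_i\log g(r_i)$, the maximum being over log-concave densities. Write $Y=(Y_1,\dots,Y_n)'$ and $W=(w_1,\dots,w_n)'$. Then $\hat\gamma$ is any measurable maximizer of $\ell(Y-W\gamma)$.

For a density $g$ with distribution function $G$, put $J_g(s)=g(G^{-1}(s))$ for $0<s<1$, and $J_g(0)=J_g(1)=0$. If $g$ is log-concave, then $J_g'=(\log g)'\circ G^{-1}$, so $J_g$ is concave [Bobkov (1996)]. This density-quantile function is also central in Feng, Kao, Xu and Samworth (2024).

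DEFINITION 2.1. $\mathcal J$ is the class of concave functions on $[0,1]$ that are positive on $(0,1)$ and zero at $0$ and $1$. Jumps at the endpoints are allowed. For $J\in\mathcal J$, define

$$a_k(J)=n\Big\{J\Big(\frac{k-1}n\Big)-J\Big(\frac kn\Big)\Big\},\qquad D_J(r)=\sum_{k=1}^na_k(J)\,r_{(k)},$$

where $r_{(1)}\le\dots\le r_{(n)}$ are the ordered entries of $r$.

The scores $a_k(J)$ are nondecreasing and sum to zero, so $D_J$ is a rank dispersion in the sense of Jaeckel (1972). Lemma A.1 shows that

$$\ell(r)=\max_{J\in\mathcal J}\ell(r,J),\qquad \ell(r,J)=n+n\int_0^1\log J-D_J(r). \tag{3}$$

Thus $\hat\gamma$ is a rank estimator whose scores are chosen by the likelihood. For fixed $J$, the criterion in (3) is finite and concave in $r$, which removes the second obstacle.

Let $Q_n=\sum_i(w_i-\bar w)(w_i-\bar w)'$ and $z_i=Q_n^{-1/2}(w_i-\bar w)$. Then $\sum_iz_i=0$ and $\sum_iz_iz_i'=\mathrm{Id}_p$.

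ASSUMPTION 2.1. The dimension $p$ is fixed, the regressors are nonrandom and $Q_n$ is nonsingular. Moreover, (i) $\max_i\|z_i\|\to0$; (ii) for some $c>0$ and all large $n$, $\sum_i|z_i't|\ge c\sqrt n\|t\|$ for every $t\in\mathbb R^p$.

ASSUMPTION 2.2. The errors are i.i.d. with distribution function $F$ and $E|u_1|<\infty$. Their density $f$ is absolutely continuous, and $I_f=\int_{\{f>0\}}(f')^2/f<\infty$.

Assumption 2.1 holds almost surely for i.i.d. regressors with a finite nonsingular covariance matrix. If such regressors are independent of the errors, our results apply by conditioning. Assumption 2.2 does not require log-concavity, symmetry or a finite variance.

Let $f_*$ be the *log-concave projection* of $F$, the unique log-concave density maximizing $\int\log g\,dF$. Write $J_*=J_{f_*}$ and

$$\psi=-J_*'\circ F,\qquad I_*=\int_0^1(J_*')^2,\qquad A=\int_0^1J_*'J_f',\qquad V=\frac{I_*}{A^2}. \tag{4}$$

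Lemma A.3 shows that $0<I_*\le A<\infty$. If $f$ is log-concave, then $f_*=f$, $\psi=-f'/f$ and $I_*=A=I_f$.

THEOREM 2.1. *Under Assumptions 2.1 and 2.2, $\hat\gamma$ exists almost surely for large $n$, and:*

(i) $Q_n^{1/2}(\hat\gamma-\gamma_0)=A^{-1}\sum_iz_i\psi(u_i)+o_p(1)\to N(0,V\,\mathrm{Id}_p)$ *in distribution.*

(ii) $\hat I=n^{-1}\sum_ka_k(J_{\hat g})^2\to I_*$ *in probability.*

For log-concave $f$ we have $V=1/I_f$. This is the information bound of the parametric model in which $f$ is known up to location. Hence $\hat\gamma$ is efficient at every log-concave density with finite information. The next theorem covers misspecification.

THEOREM 2.2. *Under Assumption 2.2,*

$$\frac1{I_f}\le V\le\frac1{I_*}\le\operatorname{var}(u_1).$$

*Moreover, $V=1/I_f$ if and only if $f$ is log-concave, and $V=\operatorname{var}(u_1)$ if and only if $f$ is normal.*

So (2) shares the dominance over normal theory methods that Chernoff and Savage (1958) found for normal scores. Also, standard errors computed from $(\hat IQ_n)^{-1}$ are never asymptotically too small. Likelihood ratio inference has the same property and needs no variance estimate.

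THEOREM 2.3. *Suppose Assumptions 2.1 and 2.2 hold, and $\gamma_0$ lies in an affine subspace $\mathcal H$ of codimension $d\ge1$. Then*

$$2\Big\{\max_\gamma\ell(Y-W\gamma)-\max_{\gamma\in\mathcal H}\ell(Y-W\gamma)\Big\}\to\frac{I_*}A\,\chi^2_d\quad\text{in distribution}.$$

*The factor $I_*/A$ is at most one, and equals one if $f$ is log-concave.*

Our last result concerns the model studied by Laha (2021).

THEOREM 2.4. *Let $Y_i=\theta_0+u_i$, where Assumption 2.2 holds and $f$ is symmetric about zero. Let $\hat\theta$ maximize $\sum_i\log g(Y_i-\theta)$ jointly over $\theta$ and the log-concave densities $g$ symmetric about zero. Then $\sqrt n(\hat\theta-\theta_0)\to N(0,V)$ in distribution, and twice the profile log-likelihood ratio at $\theta_0$ converges in distribution to $(I_*/A)\chi_1^2$.*

All four theorems are proved in the Appendix.

**3. Examples.** For gamma errors with shape $\kappa>2$ and unit scale, $f$ is log-concave and $V=\kappa-2$. The corresponding variance for least squares is $\kappa$.

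For two misspecified examples we use Theorem 2.7 of Dümbgen, Samworth and Schuhmacher (2011). It implies that a centered Laplace law $F_*$ is the projection of a symmetric $F$ if $\Delta(x)=\int_{-\infty}^x(F-F_*)$ is nonnegative and $\Delta(0)=0$. If the Laplace scale is $m$, then $I_*=m^{-2}$ and $A=2f(0)/m$. Hence $V=\{2f(0)\}^{-2}$, the variance of median regression.

First take the rescaled Student density $f(x)=\frac12(1+x^2)^{-3/2}$, which has infinite variance. With $m=1$,

$$2\Delta(x)=e^{-\operatorname{arsinh}|x|}-e^{-|x|}\ge0.$$

Here $V=1$ and $I_f=6/5$, so the efficiency is $5/6$. Since $A=I_*$, the likelihood ratio limit is exactly chi-squared.

Next take $f(x)=E[e^{-|x|/\sigma}/(2\sigma)]$, with $\sigma$ nondegenerate and bounded away from zero and infinity. The map $\sigma\mapsto\sigma e^{-|x|/\sigma}$ is convex, so the criterion holds with $m=E\sigma$. Then $V=(E\sigma^{-1})^{-2}$ and $I_*/A=(E\sigma\,E\sigma^{-1})^{-1}<1$. The likelihood ratio test is strictly conservative.

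**4. Possible extension.** We have not treated a growing number of regressors, or densities with infinite information, for which rates faster than $n^{-1/2}$ can occur. The identity (3) is deterministic and remains valid in both cases. It also applies to the residuals of a time series model and to each coordinate in independent component analysis. Those models would need replacements for the permutation bounds below, and we claim no results for them.

## APPENDIX

The letters $C$ and $c$ denote positive constants that may change from line to line. We write $\bar s=\min(s,1-s)$ and $d_1(G,G')=\int|G-G'|$. For $J\in\mathcal J$, let $\mu_J=-J''$, a nonnegative measure on $(0,1)$, and put $\mu_*=\mu_{J_*}$.

We use the following results of Dümbgen, Samworth and Schuhmacher [(2011), Theorems 2.2, 2.7 and 2.15]. Every nondegenerate $G$ with finite mean has a unique log-concave projection $g_*$, and $L(G)=\int\log g_*\,dG$ is finite. Let $G_*$ be its distribution function. A *knot* is an interior point of its support in no neighborhood of which $\log g_*$ is linear.

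(a) $G$ and $G_*$ have the same mean and the same closed convex support. The function $\int_{-\infty}^x(G-G_*)$ is nonnegative and vanishes at every knot.

(b) If $d_1(G_n,G)\to0$, then $L(G_n)\to L(G)$. The projections converge in $L_1$, and locally uniformly in the interior of the support of $g_*$.

For an empirical $G$ there are finitely many knots [Dümbgen and Rufibach (2009)].

Put $r_i(t)=u_i-z_i't$ and $\Lambda(t)=\ell(r(t))$. Since $\ell$ is unchanged by a common shift, $\hat t=Q_n^{1/2}(\hat\gamma-\gamma_0)$ maximizes $\Lambda$. Let $G_t$ be the empirical distribution of $r(t)$, and let $\hat J_t$ be the density-quantile function of its projection. Write $\tilde J=\hat J_0$, which depends only on the order statistics of the errors.

Let $R_i(t)$ be the rank of $r_i(t)$, and let $\zeta_k$ be the vector $z_i$ with $R_i(0)=k$. Define

$$B_k(t)=\sum_iz_i1\{R_i(t)\le k\},\qquad U_k=F(u_{(k)}).$$

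We need four standard probabilistic facts.

(P1) $d_1(G_0,F)\to0$ almost surely. If $\sum_ic_i^2\le C$, then

$$\sup_{x,t}\Big|\sum_ic_i\big[1\{u_i\le x+z_i't\}-F(x+z_i't)\big]\Big|=O_p(1).$$

This is the maximal inequality for the VC class of half-spaces [Pollard (1990)].

(P2) The $\zeta_k$ are a uniform random permutation of the $z_i$, independent of the order statistics. Hence $E\|\sum_kd_k\zeta_k\|^2\le Cn^{-1}\sum_kd_k^2$ for constants $d_k$. Also, $s\mapsto B_{\lfloor ns\rfloor}(0)$ is asymptotically uniformly equicontinuous [Billingsley (1968), Theorem 24.1].

(P3) Both $\max_knU_k/k$ and $\max_{m\ge5k/4}m/\{n(U_m-U_k)\}$ are $O_p(1)$, and likewise for the reflected sample. To see this, write the $U_k$ as normalized sums of exponential variables and apply the strong law.

(P4) For fixed $t$, let $P_t$ be the law under which the $r_i(t)$ are i.i.d. with density $f$. Then $P_t$ and $P_0$ are mutually contiguous [Hájek and Šidák (1967), Section VI.2].

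PROOF OF THEOREM 2.1. The lemmas used here are stated and proved at the end. With $h(x)=x-1-\log x$, define

$$\Pi(J)=n\int_0^1h(J/\tilde J),\qquad S(J)=\sum_ka_k(J)\zeta_k,\qquad S_n=\sum_iz_i\psi(u_i).$$

The Lindeberg theorem gives $S_n\to N(0,I_*\mathrm{Id}_p)$. Let $m_k(J)=a_{k+1}(J)-a_k(J)\ge0$. Summation by parts and $\sum_iz_i=0$ give

$$D_J(r(t))=D_J(u)-t'S(J)+\Gamma_J(t),\qquad\Gamma_J(t)=\sum_{k<n}m_k(J)\Gamma_k(t),$$

where

$$\Gamma_k(t)=\sum_{l\le k}\{u_{(l)}-r_{(l)}(t)\}-t'B_k(0)=\int_0^1t'\{B_k(\lambda t)-B_k(0)\}\,d\lambda. \tag{5}$$

Each $\Gamma_k$ is convex and nonnegative, because the sum of the $k$ smallest entries is the minimum over all sums of $k$ entries. Lemma A.1, applied to $r(t)$ and to $u$, now yields

$$\Lambda(t)-\Lambda(0)\le-\Pi(\hat J_t)+t'S(\hat J_t)-\Gamma_{\hat J_t}(t). \tag{6}$$

Put $M_n(t)=t'S_n-A\|t\|^2/2$. We establish four claims:

(I) $\hat t$ exists and $\hat t=o_p(\sqrt n)$.

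(II) $\hat t=O_p(1)$.

(III) $\Lambda(t)-\Lambda(0)\le M_n(t)+o_p(1)$, uniformly on bounded sets.

(IV) $\Lambda(t)-\Lambda(0)\ge M_n(t)+o_p(1)$ for each fixed $t$.

PROOF OF (I). Let $\operatorname{ad}(r)=\min_xn^{-1}\sum_i|r_i-x|$. Since the $z_i't$ sum to zero, Assumption 2.1(ii) gives

$$\operatorname{ad}(r(t))\ge c\|t\|/\sqrt n-n^{-1}\sum_i|u_i|.$$

By Lemma A.1, $\Lambda(t)\le-n\log\operatorname{ad}(r(t))$. If $n\ge p+2$, then almost surely no $r(t)$ is constant, so $\Lambda$ is continuous by (b) and attains its maximum. Since $\Lambda(0)/n\to L(F)$, we also get $\hat t=O_p(\sqrt n)$.

Fix $\rho$ and consider $\|t\|\le\rho\sqrt n$. The empirical law $\nu_t$ of the $-z_i't$ lies in the $d_1$-compact set of laws with mean zero and second moment at most $\rho^2$. By (P1) and uniform integrability, $d_1(G_t,F*\nu_t)=o_p(1)$ uniformly in $t$. By (b) and compactness, $\Lambda(t)/n=L(F*\nu_t)+o_p(1)$ uniformly.

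If $\nu$ is not a point mass and $g$ is the projection of $F*\nu$, then

$$L(F*\nu)=\int\!\!\int\log g(x+y)\,dF(x)\,d\nu(y)<L(F).$$

Indeed, the inner integral is at most $L(F)$, and by uniqueness equality holds for at most one $y$. Compactness and $\Lambda(\hat t)\ge\Lambda(0)$ therefore give $n^{-1}\sum_i|z_i'\hat t|=o_p(1)$. Assumption 2.1(ii) completes the proof. □

PROOF OF (II). Choose $\tau_n\to\infty$ with $\tau_n=o(\sqrt n)$ and $P(\|\hat t\|\le\tau_n)\to1$. All statements in this step are uniform over $\|t\|\le\tau_n$.

We have $d_1(G_t,F)=o_p(1)$. Hence $\Lambda(t)-\Lambda(0)=o_p(n)$, and $\sup\hat J_t=O_p(1)$ by Lemma A.1. By (6) and Lemma A.5(i), $\Pi(\hat J_t)=o_p(n)$. We may therefore apply Lemma A.5(ii) with a suitable $\pi_n=o(n)$. Together with Lemma A.6(iii), it gives

$$\|S(\hat J_t)-S_n\|=o_p(1)\{1+\Pi(\hat J_t)^{1/2}\}.$$

Substitute this in (6) and use $x\sqrt\Pi-\Pi\le x^2/4$ to obtain

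$$\Lambda(t)-\Lambda(0)\le t'S_n-\Gamma_{\hat J_t}(t)+o_p(1)(1+\|t\|^2). \tag{7}$$

By (b), $\hat J_t\to J_*$ locally uniformly on $(0,1)$, in probability. The measure with mass $m_k(J)$ at $k/n$ is minus the second derivative of the linear interpolant of $J$. By concavity, for each continuous $\chi$ with compact support in $(0,1)$,

$$\sum_km_k(\hat J_t)\chi(k/n)=\int\chi\,d\mu_*+o_p(1). \tag{8}$$

Lemma A.3 provides a knot $x_*$ of $f_*$ with $f(x_*)>0$ and $F(x_*)\in\operatorname{supp}\mu_*$. Choose $\delta>0$ such that $f\ge c$ within $3\delta$ of $x_*$, and let $\mathcal N=(F(x_*-\delta),F(x_*+\delta))$. With probability tending to one, $x=r_{(k)}(t)$ is within $2\delta$ of $x_*$ whenever $k/n\in\mathcal N$.

Write $v_i=z_i't$. In the absence of ties, (P1) and $\sum_iv_i=0$ give

$$t'B_k(t)\ge\sum_iv_i\{F(x+v_i)-F(x)\}-O_p(1)\|t\|.$$

The sum is at least $c\sum_i\min(v_i^2,|v_i|)$. This is at least $c\|t\|^2$, by Assumption 2.1(ii) and Jensen's inequality for $\sqrt{1+v^2}-1$.

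Ties occur at only finitely many points of a ray, and $\max_k\|B_k(0)\|=O_p(1)$ by (P1). Thus (5) gives $\Gamma_k(t)\ge c\|t\|^2-O_p(1)\|t\|$ for $k/n\in\mathcal N$. By (8), these indices have total weight bounded away from zero with probability tending to one. Since every $\Gamma_k$ is nonnegative,

$$\Gamma_{\hat J_t}(t)\ge c\|t\|^2-O_p(1)\|t\|.$$

Now (7) and $\Lambda(\hat t)\ge\Lambda(0)$ imply (II). □

PROOF OF (III). The integrand in (5) is monotone in $\lambda$. Riemann sums and Lemma A.6(i) therefore give

$$\max_k\big|\Gamma_k(t)-J_f(k/n)\|t\|^2/2\big|=o_p(1)$$

for fixed $t$. Convexity makes this uniform on bounded sets. For $0\le\chi\le1$ as in (8), it follows that

$$\Gamma_{\hat J_t}(t)\ge\frac{\|t\|^2}2\int\chi J_f\,d\mu_*+o_p(1).$$

As $\chi\uparrow1$, the integral tends to $A$ by Lemma A.3. Apply (7). □

PROOF OF (IV). Let $T(t)$ be the rank statistic of Lemma A.6(ii) with $\chi=-J_*'$, so that $T(t)=S_n-At+o_p(1)$. In particular, (III) holds with $T(0)$ in place of $S_n$. Apply that version under $P_t$, with error vector $r(t)$ and displacement $-t$. It reads

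$$\Lambda(0)-\Lambda(t)\le-t'T(t)-A\|t\|^2/2+o_p(1).$$

By (P4) this also holds under $P_0$, where the right side equals $-M_n(t)+o_p(1)$. □

Applying (IV) on arbitrarily fine finite grids of large balls gives $\Lambda(\hat t)-\Lambda(0)\ge\max M_n-o_p(1)$. By (II) and (III), the same difference is at most $M_n(\hat t)+o_p(1)$. Since $\max M_n-M_n(t)=A\|t-S_n/A\|^2/2$, we conclude that

$$\hat t=S_n/A+o_p(1),\qquad2\{\Lambda(\hat t)-\Lambda(0)\}=\|S_n\|^2/A+o_p(1). \tag{9}$$

This proves part (i).

For part (ii), let $\Pi=\Pi(\hat J_{\hat t})$. Inequality (6) gives $\Pi\le O_p(1)+o_p(1)\sqrt\Pi$, so $\Pi=O_p(1)$. By Lemma A.4, $\hat J_{\hat t}=J_{\hat g}$ inherits both properties of $\tilde J$ in Lemma A.2(i). Lemma A.2(ii) then gives $\hat I\to I_*$. □

PROOF OF THEOREM 2.2. The Cauchy–Schwarz inequality gives $A^2\le I_*I_f$, and Lemma A.3 gives $A\ge I_*$. These are the first two inequalities.

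Since $J_*(0+)=J_*(1-)=0$, the density $f_*$ is absolutely continuous, with information $I_*$. By the Cramér–Rao inequality, $1/I_*$ is at most the variance of $f_*$, with equality only if $f_*$ is normal. By (a), $F_*$ is below $F$ in convex order, so its variance is at most $\operatorname{var}(u_1)$.

If $V=1/I_f$, then $J_f$ is a positive multiple of $J_*$. The identity $f=J_f\circ F$ then shows that $f$ is positive on the interval $\{0<F<1\}$ and that $(\log f)'$ is nonincreasing there. If $V=\operatorname{var}(u_1)$, then $f_*$ is normal. Every point is then a knot, so $F=F_*$ by (a). The converses are immediate. □

PROOF OF THEOREM 2.3. The hypothesis restricts $t$ to a linear subspace of codimension $d$. The bounds in (I) and (II) used only $\Lambda(\hat t)\ge\Lambda(0)$, so they hold for the restricted maximizer. Hence (9) holds for it too, with $S_n$ replaced by its projection onto the subspace. Subtract the two expansions. □

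PROOF OF THEOREM 2.4. By uniqueness, the log-concave fit to the $2n$ points $(r,-r)$ is symmetric. The profile log-likelihood is therefore $\frac12\ell(r,-r)$, with $r_i=Y_i-\theta$. This equals $\frac12\Lambda(t)$ for a sample of size $2n$ with

$$u_{n+i}=-u_i,\qquad z_i=-z_{n+i}=(2n)^{-1/2},\qquad t=\sqrt{2n}(\theta-\theta_0).$$

Assumption 2.1 holds, and almost surely no $r(t)$ is constant when $n\ge2$. We check each use of independence.

Fact (P1) and the variance bounds in Lemma A.6 apply to the two halves separately. The variables $\zeta_1,\dots,\zeta_n$ are now independent random signs times $(2n)^{-1/2}$, independent of the order statistics, and $\zeta_{2n+1-k}=-\zeta_k$. This gives the two consequences stated in (P2). By Doob's inequality it also gives (12) below, with $e_j=0$.

Next, $2U_1,\dots,2U_n$ are uniform order statistics. This gives (P3) for indices up to $n$, and the Glivenko–Cantelli theorem covers the rest. Finally, (P4) holds with $P_t$ the location shift of the original sample. Under this shift, $r(t)$ has the law of the doubled error vector.

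Thus (9) holds. Since $\psi$ is odd, $S_n=(2/n)^{1/2}\sum_{i\le n}\psi(u_i)\to N(0,2I_*)$, and both conclusions follow. □

It remains to prove the lemmas.

LEMMA A.1. *Let $r$ be nonconstant, and let $\hat J$ be the density-quantile function of its log-concave fit. Then $\ell(r)=\ell(r,\hat J)$, and for all $J\in\mathcal J$,*

$$\ell(r,J)\le\ell(r)-n\int_0^1h(J/\hat J).$$

*Also, $\sup\hat J\le1/\operatorname{ad}(r)$ and $\ell(r)\le-n\log\operatorname{ad}(r)$.*

PROOF. Let $G$ and $\hat G$ be the empirical and fitted distributions, with quantile functions $q$ and $\hat q$. Put $H(s)=\int_0^s(\hat q-q)$. We have

$$\int_0^sq=\max_x\Big\{sx-\int_{-\infty}^xG\Big\},$$

and the corresponding maximum for $\hat G$ is attained at $\hat q(s)$. Hence (a) gives $H\ge0$, with equality at $0$, at $1$ and wherever $\hat q(s)$ is a knot. In particular, $H=0$ on the support of $\mu_{\hat J}$.

On $(0,1)$, every $J\in\mathcal J$ has the representation

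$$J(s)=J(0+)(1-s)+J(1-)s+\int\{\min(s,v)-sv\}\,\mu_J(dv).$$

Integrate it against $dq-d\hat q$. The first two terms contribute zero, because the two laws have the same mean and the same endpoints. The kernel contributes $H(v)$. Since $D_J(r)=n\int J\,dq$ and $\hat q'=1/\hat J$, we get

$$D_J(r)/n=\int_0^1J/\hat J+\int H\,d\mu_J. \tag{10}$$

If $g$ is the fitted density, then $g^b/\int g^b$ is log-concave for $b>0$. Differentiating its log-likelihood at $b=1$ gives $\ell(r)=n\int g\log g=n\int\log\hat J$. Together with (10), this proves the first two assertions.

Finally, concavity gives $\hat J(s)\ge\bar s\sup\hat J$, and $\int\bar s\,dq=\operatorname{ad}(r)$. So $1=\int\hat J\,dq\ge\operatorname{ad}(r)\sup\hat J$, which proves the rest. □

We next define an envelope. Let $\phi=(f'/f)\circ F^{-1}$. Then $\int\phi=0$, $\int\phi^2=I_f$, $J_f(s)=\int_0^s\phi$ and $f=J_f\circ F$. Let $\Phi(s)$ be the integral over $(0,s)$ of the decreasing rearrangement of $|\phi|$, and extend $\Phi$ as a constant beyond $1$.

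The function $\Phi$ is concave and nondecreasing, and $J_f(s)\le\Phi(\bar s)$. The Cauchy–Schwarz and Hardy inequalities give

$$\Phi(s)=o(\sqrt s)\ \text{ as }s\to0,\qquad\int_0^1\{\Phi(s)/s\}^2\,ds\le4I_f. \tag{11}$$

Since $\Phi(s)/s$ is nonincreasing, the sequence $b_j=2^{j/2}\Phi(2^{-j})$ is square summable.

LEMMA A.2. (i) *$\tilde J\to J_*$ locally uniformly on $(0,1)$ in probability, and $\sup_s\tilde J(s)/\Phi(\bar s+1/n)=O_p(1)$.*

(ii) *If random $J_n\in\mathcal J$ have these two properties, then $s\mapsto a_{\lceil ns\rceil}(J_n)$ converges to $-J_*'$ in $L_2(0,1)$, in probability.*

PROOF. (i) The convergence follows from (b). On $(0,1)$, $\tilde J$ is piecewise linear and $\Phi(\bar s+1/n)$ is concave. Their ratio is therefore largest at a kink $s_0$ of $\tilde J$ or at an endpoint, where we use one-sided limits. By reflection, assume $s_0\le1/2$.

Use the notation of Lemma A.1 with $r=u$. We have $H(s_0)=0$ and $H\ge0$. Also $\hat q(s_0+)\le q(s_0+)$. For $s_0>0$ this follows from $H'(s_0-)\le0$, and for $s_0=0$ it follows from (a). With $\delta=s_0/2+4/n$, we obtain

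$$\int_{s_0}^{s_0+\delta}\{\hat q(s)-\hat q(s_0+)\}\,ds\ge\int_{s_0}^{s_0+\delta}\{q(s)-q(s_0+)\}\,ds.$$

For $n\ge32$ we have $s_0+\delta\le7/8$, so $\tilde J\ge\tilde J(s_0+)/8$ inside this interval. The left side is thus at most $4\delta^2/\tilde J(s_0+)$.

The right side is at least $\delta(u_{(m)}-u_{(k)})/2$, where $k=\lfloor ns_0\rfloor+1$ and $m=\lceil5ns_0/4+2\rceil\ge5k/4$. Since $f\le\Phi\circ F$,

$$u_{(m)}-u_{(k)}\ge(U_m-U_k)/\Phi(U_m).$$

The quantities $m/n$, $\delta$ and $s_0+1/n$ are comparable. Fact (P3) and concavity of $\Phi$ now give $\tilde J(s_0+)\le O_p(1)\Phi(s_0+1/n)$.

(ii) The linear interpolant of $J_n$ at the points $k/n$ is concave, nonnegative and bounded by $O_p(1)\Phi(\bar s)$. Its derivative $-a_{\lceil ns\rceil}(J_n)$ is therefore bounded in absolute value by $O_p(1)\Phi(\bar s)/\bar s$. By concavity, the derivative converges in probability to $J_*'(s)$ for almost every $s$. Apply (11) and dominated convergence. □

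LEMMA A.3. *We have $J_*(s)\le C\Phi(\bar s)$ and $\mu_*\ne0$. At each knot of $f_*$, $F=F_*$ and $f\ge f_*>0$. Moreover,*

$$0<I_*=\int J_*\,d\mu_*\le\int J_f\,d\mu_*=A<\infty.$$

PROOF. The bound follows from Lemma A.2(i). Thus $J_*$ tends to zero at both endpoints, and since it is positive in between, $\mu_*\ne0$.

The function $\int_{-\infty}^x(F-F_*)$ is twice continuously differentiable near a knot and has a minimum there. This gives $F=F_*$ and $f\ge f_*$ at the knot. Hence $J_f\ge J_*$ on the support of $\mu_*$.

The two identities follow by integration by parts. Indeed, $|J_*'(s)|\le C\Phi(\bar s)/\bar s$, so (11) makes the integrals finite and the boundary terms zero. □

LEMMA A.4. *Let $J\in\mathcal J$ and $\Pi=\Pi(J)$. If $n\bar s\ge1+\Pi$, then*

$$|J(s)-\tilde J(s)|\le C\tilde J(s)\{\Pi/(n\bar s)\}^{1/3}.$$

*If $1+\Pi\le K\le n/2$, then $J\le C\tilde J(K/n)$ on $[0,K/n]$, and likewise at the other endpoint.*

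PROOF. A positive concave function on $(0,1)$ has logarithmic derivative at most $1/\bar s$ in absolute value. If $|\log(J/\tilde J)(s)|=x$, then $|\log(J/\tilde J)|\ge x/2$ on an interval of length $c\bar s\min(x,1)$. Since $h(e^y)\ge c\min(y^2,|y|)$, it follows that

$$\Pi\ge cn\bar s\min(x^3,x).$$

When $n\bar s\ge1+\Pi$, this bounds $x$ by a constant and gives the first assertion. The second follows because concavity gives $J(s)\le2J(K/n)$ for $s\le K/n$. □

The next lemma is the uniform orthogonality property described in the Introduction.

LEMMA A.5. (i) $\sup_{J\in\mathcal J}\|S(J)\|/\sup J=O_p(\sqrt n)$.

(ii) *For every sequence $\pi_n=o(n)$,*

$$\sup_{J:\,\Pi(J)\le\pi_n}\frac{\|S(J)-S(\tilde J)\|}{1+\Pi(J)^{1/2}}=o_p(1).$$

PROOF. We treat the indices $k\le\lceil n/2\rceil$. The others are handled by reflection.

Put $s_j=2^{-j}$ and $N_j=ns_j$, for $1\le j\le\log_2n$. Group $j$ consists of the indices with $N_j/2<k\le N_j$. For odd $n$, the middle index is added to group 1. Divide group $j$ into $O(N_j^{1/9})$ blocks of consecutive indices, each of length comparable to $N_j^{8/9}$.

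For a block $\mathcal B$, let $Z(\mathcal B)$ be the largest norm of a sum of the $\zeta_k$ over an initial segment of $\mathcal B$. Over the blocks of group $j$, define

$$\xi_j=s_j^{-1/2}\sum_{\mathcal B}Z(\mathcal B),\qquad\omega_j=s_j^{-1/2}\max_{\mathcal B}Z(\mathcal B).$$

Let $y_1\ge y_2\ge\cdots$ be the ordered values of $\|z_i\|$, followed by zeros. Put $c_l=2^{l/2}y_{2^l}$ and $e_j=\sum_{l\ge0}2^{-|j-l|/4}c_l$. We claim that

$$E\xi_j\le CN_j^{1/18},\qquad E\omega_j\le C(N_j^{-1/36}+e_j). \tag{12}$$

In sampling without replacement from a centered population, the $k$th partial sum divided by $n-k$ is a martingale. Also, convex moments of a sum are bounded by those under sampling with replacement [Hoeffding (1963), Theorem 4]. By Doob's inequality, blocks of length at most $n/2$ therefore satisfy the second and fourth moment maximal bounds for independent sampling, up to constants. The second moment bound is $EZ(\mathcal B)^2\le C|\mathcal B|/n$, which gives the first part of (12).

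For the second part, separate the $2^j$ largest vectors $z_i$. Their expected total norm in group $j$ is at most $Cs_j\sum_{i\le2^j}y_i$. Replace them by zero and recenter the population. The recentering changes partial sums by at most the same order. For the resulting population,

$$\sum_{\mathcal B}EZ(\mathcal B)^4\le C\Big(s_j^2N_j^{-1/9}+s_j\sum_{i>2^j}y_i^4\Big).$$

Consequently,

$$E\omega_j\le C\Big\{N_j^{-1/36}+2^{-j/2}\sum_{i\le2^j}y_i+\Big(2^j\sum_{i>2^j}y_i^4\Big)^{1/4}\Big\}.$$

Splitting the two sums dyadically bounds the last two terms by $Ce_j$. This proves (12).

We have $\sum_lc_l^2\le2p$, and each $c_l\to0$ by Assumption 2.1(i). Hence $(e_j)$ is bounded in $\ell_2$ and tends to zero coordinatewise. Since $(b_j)\in\ell_2$, we get $\sum_jb_je_j\to0$. Also $\sum_jb_jN_j^{-a}\to0$ for every $a>0$, because $b_j\to0$ and the $N_j$ form a geometric sequence. Thus (12) implies

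$$\sum_jN_j^{-1/2}\xi_j=O_p(1),\qquad\sum_jb_j(N_j^{-2/9}\xi_j+\omega_j)=o_p(1). \tag{13}$$

These random variables do not depend on $J$.

In group $j$, the scores are monotone and satisfy $|a_k(J)|\le CJ(k/n)/s_j$. By summation by parts, the contribution of this group to $S(J)$ has norm at most

$$C\sqrt n\,N_j^{-1/2}\xi_j\max_{k\in\text{group }j}J(k/n). \tag{14}$$

Together with (13), this proves (i).

For (ii), write $\Pi=\Pi(J)$ and $K=8(1+\Pi)$, so that $K=o(n)$ uniformly. First consider the groups with $N_j<K$. By Lemmas A.2 and A.4 and by (11), both $J$ and $\tilde J$ are bounded there by

$$O_p(1)\Phi(K/n)=o_p(1)\sqrt{K/n}.$$

By (13) and (14), these groups contribute $o_p(1)\sqrt K$ in total.

Now let $N_j\ge K$, and put $d_k=a_k(J)-a_k(\tilde J)$. At the grid points that enter group $j$, Lemmas A.2 and A.4 give

$$J+\tilde J\le O_p(1)\Phi(s_j),\qquad|J-\tilde J|\le O_p(1)\Phi(s_j)(\Pi/N_j)^{1/3},$$

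with factors that do not depend on $J$ or $j$. By the first bound and monotonicity of the scores, the total variation of $(d_k)$ over the group is at most $O_p(1)\Phi(s_j)/s_j$. The sum of the $d_k$ over a block telescopes. By the second bound, each block average is therefore at most

$$O_p(1)\{\Phi(s_j)/s_j\}\,\Pi^{1/3}N_j^{-2/9}$$

in absolute value. Split $d_k$ into its block average and the deviation from that average, and sum the deviations by parts within each block. This gives

$$\Big\|\sum_{k\in\text{group }j}d_k\zeta_k\Big\|\le O_p(1)\,b_j\big(\Pi^{1/3}N_j^{-2/9}\xi_j+\omega_j\big).$$

By (13), the sum over these groups is $o_p(1)(1+\Pi^{1/3})$. This proves (ii). □

The first two parts of the last lemma are forms of the asymptotic linearity of rank statistics [Hájek and Šidák (1967), Jurečková (1971)]. We include a proof under our assumptions.

LEMMA A.6. *For fixed $t$:*

(i) $\max_k\|B_k(t)-B_k(0)-J_f(k/n)t\|=o_p(1)$.

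(ii) *For $\chi\in L_2(0,1)$, let $\chi_k$ be its average over $((k-1)/n,k/n)$, and let $T_\chi(t)=\sum_iz_i\chi_{R_i(t)}$. Then*

$$T_\chi(t)=\sum_iz_i\chi(F(u_i))+t\int_0^1\chi J_f'+o_p(1).$$

(iii) $S(\tilde J)=S_n+o_p(1)$.

PROOF. By (P2) under $P_t$ and by (P4), $s\mapsto B_{\lfloor ns\rfloor}(t)$ is asymptotically uniformly equicontinuous under $P_0$. Fix $s\in(0,1)$ and $x$ with $F(x)=s$. Since $G_t(x)\to s$ in probability,

$$B_{\lfloor ns\rfloor}(t)=\sum_iz_i1\{u_i\le x+z_i't\}+o_p(1).$$

The difference between this sum and its value at $t=0$ has mean tending to $f(x)t=J_f(s)t$, and variance $O(\max_i\|z_i\|)$. Equicontinuity now gives (i).

The same calculation gives (ii) for $\chi=1_{(0,s]}$, and hence for step functions. If $\chi^{(n)}\to0$ in $L_2$, then $T_{\chi^{(n)}}(t)=o_p(1)$ under $P_t$ by (P2), and under $P_0$ by (P4). The two terms on the right side of (ii) then also tend to zero, the first by a variance bound. Approximation by step functions proves (ii).

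For (iii), take $\chi=-J_*'$ and condition on the order statistics, which determine $\tilde J$. Fact (P2) and Lemma A.2(ii) give $S(\tilde J)-T_\chi(0)=o_p(1)$. Apply (ii) with $t=0$. □
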